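\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[skins,breakable]{tcolorbox}
\usepackage[a4paper,left=2cm,right=2cm,top=1.7cm,bottom=1.7cm]{geometry}

\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Dir}{\mathcal{D}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\Carl}{\operatorname{Carl}}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\title{Interpolating sets for the Dirichlet space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The counterexamples \cite{CFG26,Mal26} to the Brown--Shields conjecture show that analytic functions with finite Dirichlet integral obey constraints which capacity does not detect. We determine these constraints for interpolation problems. We characterize geometrically all onto interpolating sequences for the Dirichlet space. This problem goes back to Bishop, and had been solved for sequences of finite associated measure. We also prove that the Dirichlet space and the Sobolev space $W^{1,2}$ have the same traces on a separated sequence, or on a compact subset of the circle, exactly when the set is porous in the sense of capacity.
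\end{abstract}

\maketitle

\subsection{Reduction to a $\dbar$-estimate and a discussion}

We write $dA$ and $m$ for the normalized measures on the disk $\D$ and the circle $\T$, and $|B|=m(B)$. The Dirichlet space $\Dir$ has the norm $\|f\|_\Dir^2=|f(0)|^2+D(f)$, where $D(f)=\int_\D|f'|^2\,dA$. Up to equivalence of norms, it consists of the analytic members of the Sobolev space $\W=W^{1,2}(\D)$. A function in $\W$ has a quasi-continuous trace on $\T$, defined quasi-everywhere (q.e.). For $f\in\Dir$ the trace is the radial limit. We put
\[
\rho(z,w)=\Big|\frac{z-w}{1-\bar wz}\Big|,\qquad d(z)=1+\log\frac1{1-|z|^2}.
\]

An infinite sequence $Z=(z_j)$ of distinct points of $\D$ is \emph{onto interpolating} if, whenever $\sum_j|a_j|^2/d(z_j)<\infty$, some $f\in\Dir$ satisfies $f(z_j)=a_j$ for all $j$. A sequence is \emph{separated} if $\inf_{j\ne k}\rho(z_j,z_k)>0$. In that case we fix $\eta\in(0,1/4)$ so small that the disks $\Delta_j=\{|z-z_j|<\eta(1-|z_j|)\}$ have disjoint doubles. For open sets $A,B\subseteq\D$, the condenser capacity is
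\[
\Capa(A,B)=\inf\{\|u\|_\W^2: u=1\text{ a.e. on }A,\ u=0\text{ a.e. on }B\},\qquad \inf\emptyset=\infty .
\]

The letters $P,Q,R,S,U$ denote half-open dyadic arcs, $\T$ included, and $Q_\pm$ are the halves of $Q$. The boxes
\[
T_Q=\{r\zeta:\zeta\in Q,\ 1-|Q|\le r<1-|Q|/2\}
\]
partition $\D$. Let $z_Q=(1-|Q|)\zeta_Q$, where $\zeta_Q$ is the midpoint of $Q$. We call $Q$ \emph{marked}, and set $n_Q=1$, if $T_Q$ meets $Z$. Otherwise $n_Q=0$. Put $b_Q=1$ on the arcs of length $2^{-N}$, and compute $b_Q$ on longer arcs from
\begin{equation}\label{E:Rec}
b_Q=n_Q-1+2\sqrt{b_{Q_+}b_{Q_-}} .
\end{equation}
These numbers increase with $N$, and from now on $b_Q\in[1,\infty]$ denotes their limit. For $M>0$, the \emph{hull} of $Z$ is the open set
\begin{equation}\label{E:Hull}
H=\{z\in\D:h(z)>M\},\qquad h(z)=\sum_Q\Big(1-\frac1{b_Q}\Big)\big(1-\rho(z,z_Q)^2\big).
\end{equation}
It depends only on which boxes meet $Z$.

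\begin{thm}\label{T:Onto}
Let $M$ be larger than a certain numerical constant $M_0$. A sequence $Z$ is onto interpolating for $\Dir$ if and only if it is separated and
\begin{equation}\label{E:CapCond}
\limsup_{j\to\infty}\ d(z_j)\,\Capa\Big(\Delta_j,\ H\cup\bigcup_{k\ne j}\Delta_k\Big)<\infty .
\end{equation}
\end{thm}

Bishop \cite{Bis94} and Marshall and Sundberg \cite{MS94} described the sequences for which restriction maps $\Dir$ both into and onto the weighted $\ell^2$ space. Bishop also studied the onto property alone. It is equivalent to the existence of $f_j\in\Dir$ with $f_j(z_k)=\delta_{jk}$ and $\|f_j\|^2_\Dir\lesssim1/d(z_j)$, and this remains true in all complete Pick spaces \cite{CDH24}. That criterion is a statement about analytic functions. The closest geometric result is due to Chalmoukis \cite{Cha21}. Under the hypothesis $\sum_j1/d(z_j)<\infty$, he characterized the onto interpolating sequences by a condition which is, in essence, \eqref{E:CapCond} with $H$ deleted. There are onto interpolating sequences for which this sum diverges \cite{ARS16}. Theorem~\ref{T:Onto} needs no extra hypothesis, and Proposition~\ref{P:Example} shows that $H$ cannot be deleted, even for zero sets of smooth functions.

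The hull comes from the effect exploited in \cite{CFG26} and \cite{Mal26}. An analytic function which is very small on a short arc must be small on a much longer one, while a Sobolev function need not be. The geometric mean in \eqref{E:Rec} keeps track of this.

Our second theorem says when the effect is harmless. Let $Z$ be separated and let $E\subseteq\T$ be compact. Either may be empty. We call the pair $(Z,E)$ \emph{free} if for every $u\in\W$ there is $f\in\Dir$ such that $f=u$ q.e. on $E$ and $f(z_j)$ equals the mean of $u$ over $\Delta_j$ for every $j$. Let $X_Q$ be the union of $E\cap Q$ and all marked arcs $P\subseteq Q$, and put
\[
r_Q=\sup_\mu\frac{\mu(Q)^2}{\sum_{P\subseteq Q}\mu(P)^2}.
\]
The supremum is over the non-zero finite measures on $X_Q$, and $r_Q=0$ if $X_Q$ is empty. The denominator is comparable to $\iint\log(20|Q|/|s-t|)\,d\mu(s)\,d\mu(t)$, see \cite{BP92}. So $r_Q$ is the logarithmic capacity of $X_Q$ after $Q$ is rescaled to unit size.

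\begin{thm}\label{T:Free}
The pair $(Z,E)$ is free if and only if it is \emph{porous in capacity}: there is an integer $k$ such that every $Q$ contains an arc $P$ with $|P|\ge2^{-k}|Q|$ and $r_P\le1/8$.
\end{thm}

For H\"older classes, Dyn'kin \cite{Dyn79} proved that a closed subset of $\T$ is free exactly when it is porous in the ordinary sense. Theorem~\ref{T:Free} is the counterpart for $\Dir$, in which the holes need not be empty. Interpolation of continuous functions on polar sets was treated by Peller and Khrushchev \cite{PK82}.

We do not characterize cyclic vectors here. But Theorem~\ref{T:Free} does bear on Question~11 of \cite{BS84}, which asks whether outer functions generate subspaces of the form $\Dir_F=\{f\in\Dir:f=0\text{ q.e. on }F\}$, and which has a negative answer in general \cite{CFG26}.

\begin{cor}
If $E$ is porous in capacity, then every closed shift-invariant subspace $\mathcal M$ with $\Dir_E\subseteq\mathcal M\subseteq\Dir$ equals $\Dir_F$ for some $F\subseteq\T$.
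\end{cor}

\begin{proof}
Let $\mathcal H=H^{1/2}(\T)$, and let $\mathcal H_F$ consist of its members which vanish q.e. on $F$. By Theorem~\ref{T:Free}, the natural map $\Dir/\Dir_E\to\mathcal H/\mathcal H_E$ is an isomorphism. Hence $\mathcal M+\mathcal H_E$ is closed, and it meets $\Dir$ in $\mathcal M$. Smooth functions multiply $\mathcal H$, so the shift on $\mathcal H/\mathcal H_E$ has spectrum inside $E$. Since $E\neq\T$, its resolvent set is connected and contains $0$. Therefore $\mathcal M+\mathcal H_E$ is invariant under both $\zeta$ and $\bar\zeta$. By \cite{RRS94}, each such closed subspace of $\mathcal H$ has the form $\mathcal H_F$.
\end{proof}

The sufficiency in both theorems reduces to one estimate, Proposition~\ref{P:Main}, for solutions of $\dbar v=w$ which vanish on $Z$ and $E$. The same estimate localizes the trace problem for an arbitrary separated sequence to its hull (Corollary~\ref{C:Trace}).

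\subsection{The heart of the matter}

\subsubsection{Dyadic weights.}
A \emph{weight} is a family of numbers $t_Q\in[0,1]$. We associate with it
\[
\sigma_Q=\sum_{P\subseteq Q}t_P\frac{|P|}{|Q|},\qquad A(P,P')=\sum_{P\subsetneq Q\subseteq P'}t_Q,
\]
and the functions
\[
h(z)=\sum_Qt_Q\big(1-\rho(z,z_Q)^2\big),\qquad\lambda(z)=\sum_Qt_Q\frac{(1-|z_Q|^2)^2}{|1-\bar z_Qz|^2}.
\]
The weight is \emph{admissible} for $(Z,E)$, with constant $C_0\geq1$, if $\sigma_\T<\infty$ and the following hold.
\begin{itemize}
\item[(W1)] $t_{Q_+}+t_{Q_-}\le t_Q+C_0t_Q^2$ for every $Q$.
\item[(W2)] $\sigma_Q\le C_0t_Q$ whenever $t_Q\le1/C_0$.
\item[(W3)] $t_Q\ge1/2$ on marked arcs, and $\sum_{Q\ni\zeta}t_Q=\infty$ for q.e. $\zeta\in E$.
\end{itemize}
Condition (W2) implies that, with $C_2=C_0\log2$,
\begin{equation}\label{E:Growth}
\sigma_P\lesssim t_P\,e^{C_2A(P,P')}(1+\sigma_{P'}),\qquad P\subseteq P'.
\end{equation}
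This is clear if $t_P\le1/C_0$. Otherwise, ascend from $P$ until reaching either an arc with $t\le1/C_0$ or the arc $P'$. This takes $i\le1+C_0A(P,P')$ steps, and the last arc has $\sigma\le1+\sigma_{P'}$. Since $\sigma_{Q_\pm}\le2\sigma_Q$, we get $\sigma_P\le2^i(1+\sigma_{P'})$.

\subsubsection{Dyadic geometry.}
Let $\N(R)$ consist of the dyadic arcs containing $R$ and their neighbours of the same length. Let $U(R,S)$ be the smallest member of $\N(R)$ which contains $S$. If $P\in\N(R)$ and $|P|\le|U|$, we write $P^U$ for the ancestor of $P$ of length $|U|$. It also belongs to $\N(R)$.

\begin{lem}\label{L:Geometry}
Let $t$ be a weight with $\sigma_\T<\infty$. Let $z\in T_R$, $\xi\in T_S$ and $U=U(R,S)$. Then $|1-\bar\xi z|\asymp|U|$, and
\begin{equation}\label{E:hBounds}
h(z)\lesssim\sum_{P\in\N(R)}\sigma_P\frac{|R|}{|P|},\qquad\sum_{P\in\N(R),\,|P|\ge|U|}\sigma_P\frac{|S|}{|P|}\lesssim h(\xi).
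\end{equation}
Moreover, for each $P\in\N(R)$ with $|P|\le|U|$,
\begin{equation}\label{E:Lambda}
\lambda(z)-\lambda(\xi)\ge c_1A(P,P^U)-C_1\Big(1+\log\frac{|U|}{|S|}\Big).
\end{equation}
All constants are numerical, and $c_1>0$.
\end{lem}

\begin{proof}
Put $L=|1-\bar\xi z|$. Clearly $L\lesssim|U|$. If $|U|=|R|$ or $U=S$, the reverse bound follows from $L\ge\max(1-|z|,1-|\xi|)$. Otherwise the half of $U$ containing $S$ is not in $\N(R)$, so it is separated from $R$ by an arc of length $|U|/2$.

In particular $1-\rho(z,z_Q)^2\asymp|Q||R|/|U(R,Q)|^2$. Grouping the arcs $Q$ according to $U(R,Q)$ gives the first bound in \eqref{E:hBounds}. For the second, note that $|1-\bar z_Q\xi|\lesssim|P|$ whenever $Q\subseteq P$ and $P$ occurs in the sum. For fixed $Q$, the sum of $|P|^{-2}$ over these $P$ is therefore $\lesssim|1-\bar z_Q\xi|^{-2}$.

To prove \eqref{E:Lambda}, we use that for every $w\in\D$ and $s>0$,
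\begin{equation}\label{E:Area}
\sum_{Q:\,|1-\bar z_Qw|\le s}|Q|^2\lesssim s^2,
\end{equation}
as one sees by comparing areas. Call $Q$ \emph{close} if $|1-\bar z_Qz|\le CL$, where $C\ge2$ is a large numerical constant. The arcs $Q$ with $P\subseteq Q\subseteq P^U$ are close, and each contributes $\gtrsim t_Q$ to $\lambda(z)$. By \eqref{E:Area}, applied on dyadic scales between $1-|\xi|$ and $(C+1)L$, all close arcs together contribute $\lesssim1+\log(|U|/|S|)$ to $\lambda(\xi)$. If $Q$ is not close, then since $|z-\xi|\le L$, its contributions to $\lambda(z)$ and $\lambda(\xi)$ differ by $O(L|Q|^2|1-\bar z_Qz|^{-3})$. By \eqref{E:Area}, these differences sum to $O(1)$.
\end{proof}

\subsubsection{The main estimate.}
The kernel below follows the pattern of Jones's solution of the $\dbar$-equation \cite{Jon83}. The function $\lambda$ is modelled on one used by Luecking \cite{Lue96} for Bergman zero sets.

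\begin{tcolorbox}[colback=red!3,colframe=red!28,breakable]
\begin{prop}\label{P:Main}
Let $Z$ be separated, let $E\subseteq\T$ be compact, and let $t$ be admissible for $(Z,E)$. For $M>0$, put $\Omega=\{h>M\}\cup\bigcup_j\Delta_j$. If $w\in L^2(\D)$ vanishes a.e. on $\Omega$, then there is $v\in\W$ with
\[
\dbar v=w,\qquad v(z_j)=0\ \text{ for all }j,\qquad v=0\ \text{ q.e. on }E,\qquad\|v\|_\W\le C\|w\|_{L^2}.
\]
The constant $C$ depends only on $C_0$, $M$ and $\eta$.
\end{prop}

\begin{proof}
We construct $v$ linearly in $w$. The vanishing conditions survive limits in $\W$, because $v$ is analytic on each $\Delta_j$ and traces converge q.e. along a subsequence. So we may assume that $w$ has compact support.

\emph{Step 1: the kernel.} Each box contains boundedly many points of $Z$, so (W3) gives $\sum_j(1-\rho(z,z_j)^2)\lesssim h(z)<\infty$. Let $B$ be the Blaschke product of $Z$. Then $(1-|z|)|B'(z)|\lesssim h(z)$, and $|B|\gtrsim1$ outside $\Omega$. The function
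\[
\Phi(z)=\sum_Qt_Q(1-|z_Q|^2)\frac{1+\bar z_Qz}{1-\bar z_Qz}
\]
satisfies $\lambda\le\operatorname{Re}\Phi\le\lambda+h$ and $(1-|z|^2)|\Phi'(z)|\le2h(z)$. Set
\[
C_3=C_0+(1+C_0)^2,\qquad K_0=\frac{C_3+1}2,\qquad K=\frac{C_2+K_0}{c_1},
\]
and fix an integer $N\ge C_1K+1$. For $G=Be^{-K\Phi}$ we have
\begin{equation}\label{E:G}
|G(z)|\le e^{-K\lambda(z)},\qquad(1-|z|)|G'(z)|\lesssim h(z)e^{-K\lambda(z)},\qquad|G(\xi)|\gtrsim e^{-K\lambda(\xi)}\quad(\xi\notin\Omega).
\end{equation}
For $\xi\notin\Omega$ define
\[
\kappa(z,\xi)=\frac1{z-\xi}\,\frac{G(z)}{G(\xi)}\Big(\frac{1-|\xi|^2}{1-\bar\xi z}\Big)^N,\qquad v(z)=\int_{\D\setminus\Omega}\kappa(z,\xi)w(\xi)\,dA(\xi).
\]
The function $\kappa(z,\xi)-1/(z-\xi)$ is analytic in $z$, so $\dbar v=w$. Clearly $v(z_j)=0$. Near $\T$, the function $v$ is $G$ times a bounded analytic function. Since $\lambda(r\zeta)\gtrsim\sum_{Q\ni\zeta,\,|Q|\ge1-r}t_Q$, condition (W3) shows that $v$ has radial limit $0$ q.e. on $E$. It remains to estimate $\|v\|_\W$.

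By \eqref{E:Lambda} and \eqref{E:G}, we have $|(z-\xi)\kappa(z,\xi)|\lesssim1$. Hence $\|v\|_{L^2}\lesssim\|w\|_{L^2}$. For the gradient, fix $R$, and let $T_R^*$ be the set of points within hyperbolic distance $1$ of $T_R$. On $T_R$ write $v=v_1+v_2$, where $v_1$ is the integral over $T_R^*$.

\emph{Step 2: the near part.} By the Schwarz lemma, $|\kappa(z,\xi)-1/(z-\xi)|\lesssim1/(1-|\xi|)$ for all $z\in\D$. So the $z$-derivative of this difference is $O(|R|^{-2})$ on $T_R\times T_R^*$. The gradient of the Cauchy transform is bounded on $L^2$. Therefore $\int_{T_R}|\nabla v_1|^2\,dA\lesssim\int_{T_R^*}|w|^2\,dA$, and the sum over $R$ is $\lesssim\|w\|^2_{L^2}$.

\emph{Step 3: the far part.} Let $z\in T_R$ and $\xi\in T_S\setminus(\Omega\cup T_R^*)$, and put $U=U(R,S)$. Then $|z-\xi|\asymp|U|$, and \eqref{E:G} gives
\[
|R|\,|\partial_z\kappa(z,\xi)|\lesssim\frac1{|U|}\Big(\frac{|S|}{|U|}\Big)^Ne^{-K(\lambda(z)-\lambda(\xi))}\Big(h(z)+\frac{|R|}{|U|}\Big).
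\]
We bound $h(z)$ by \eqref{E:hBounds}. Since $h(\xi)\le M$, the terms with $|P|\ge|U|$ sum to $O(|R|/|S|)$, and $\sigma_{P^U}\lesssim|U|/|S|$ whenever $P\in\N(R)$ and $|P|\le|U|$. Applying \eqref{E:Growth} to the remaining terms, we obtain
\[
h(z)+\frac{|R|}{|U|}\lesssim\frac{|U|}{|S|}\Big(\frac{|R|}{|U|}+\sum_{P\in\N(R),\,|P|\le|U|}\frac{|R|}{|P|}\,t_P\,e^{C_2A(P,P^U)}\Big).
\]
Now use \eqref{E:Lambda} in each term. By the choice of $K$ and $N$,
\begin{equation}\label{E:KernelBound}
|R||S|\,|\partial_z\kappa(z,\xi)|\lesssim\frac{|S|}{|U|}\Big(\frac{|R|}{|U|}+\sum_{P\in\N(R),\,|P|\le|U|}\frac{|R|}{|P|}\,t_P\,e^{-K_0A(P,P^U)}\Big).
\end{equation}
Let $w_S=\|w\|_{L^2(T_S)}$, so that $\int_{T_S}|w|\,dA\lesssim|S|w_S$. Put
\[
\omega_U=\sum_{S\subseteq U}\frac{|S|}{|U|}w_S,\qquad\tilde\omega_P=\sum_{U}\omega_U,\qquad V_P=\sum_{P'\supseteq P}\tilde\omega_{P'}e^{-K_0A(P,P')},
\]
where the middle sum is over the arcs $U$ of length $|P|$ at most two steps away from $P$. In \eqref{E:KernelBound}, the arc $U$ is at most two steps away from $P^U$. Integrating against $|w|$, we therefore find
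\[
|R|\,|v_2'(z)|\lesssim\sum_{P\in\N(R)}\frac{|R|}{|P|}\,(\omega_P+t_PV_P),\qquad z\in T_R .
\]
By the Cauchy--Schwarz inequality, the square of the right-hand side is $\lesssim\sum_{P\in\N(R)}(|R|/|P|)^{3/2}(\omega_P+t_PV_P)^2$. A given $P$ lies in $\N(R)$ for at most $3\cdot2^i$ arcs $R$ of length $2^{-i}|P|$. Hence
\begin{equation}\label{E:Far}
\sum_R\int_{T_R}|v_2'|^2\,dA\lesssim\sum_P\omega_P^2+\sum_Pt_P^2V_P^2 .
\end{equation}
Similarly $\omega_U^2\lesssim\sum_{S\subseteq U}(|S|/|U|)^{1/2}w_S^2$, and so $\sum_P\omega_P^2\le\sum_P\tilde\omega_P^2\lesssim\|w\|_{L^2}^2$.

\emph{Step 4: an iteration.} Fix $Q$, and write $t=t_Q$, $t_\pm=t_{Q_\pm}$ and $a=e^{-K_0t}V_Q$. Then $V_{Q_\pm}=a+\tilde\omega_{Q_\pm}$, so
\[
t_\pm V_{Q_\pm}^2\le(t_\pm+t_\pm^2)a^2+2\tilde\omega_{Q_\pm}^2 .
\]
By (W1), $\sum_\pm(t_\pm+t_\pm^2)\le t(1+C_3t)$. Also $(1+C_3t)e^{-2K_0t}\le e^{-t}\le1-t/2$. Thus
\[
\tfrac12t_Q^2V_Q^2+t_{Q_+}V_{Q_+}^2+t_{Q_-}V_{Q_-}^2\le t_QV_Q^2+2\tilde\omega_{Q_+}^2+2\tilde\omega_{Q_-}^2 .
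\]
We sum this over the first $n$ generations, use $V_\T=\tilde\omega_\T$, and let $n\to\infty$. The result is $\sum_Qt_Q^2V_Q^2\le4\sum_Q\tilde\omega_Q^2$. Together with \eqref{E:Far}, this completes the proof.
\end{proof}
\end{tcolorbox}

\subsection{The hull}

\subsubsection{The weight of a sequence.}
In this section $E=\emptyset$ and $t_Q=1-1/b_Q$, so that $h$ is the function in \eqref{E:Hull}. Consider a finite stage of the recursion. By \eqref{E:Rec}, the difference $\log b_Q-\frac12(\log b_{Q_+}+\log b_{Q_-})$ equals $-\log(1-t_Q/2)$ if $Q$ is unmarked. If $Q$ is marked, it equals $\log2$, and $t_Q\ge1/2$. In both cases it lies between $t_Q/2$ and $2t_Q$. Summing over the subarcs of $Q$ and passing to the limit gives
\begin{equation}\label{E:Mass}
\tfrac12\sigma_Q\le\log b_Q\le2\sigma_Q .
\end{equation}
If $b_\T=\infty$, then $h\equiv\infty$ and $H=\D$. If $b_\T<\infty$, then $t$ is admissible with $C_0=8$. Indeed, (W3) is clear, and (W1) is trivial when $t_Q\ge1/2$. When $t_Q<1/2$, the arc $Q$ is unmarked, and
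\[
t_{Q_+}+t_{Q_-}\le\log(b_{Q_+}b_{Q_-})=2\log\frac{b_Q+1}2\le b_Q-1\le t_Q+2t_Q^2,\qquad\sigma_Q\le2\log b_Q\le4t_Q .
\]

\begin{cor}\label{C:Trace}
Let $Z$ be separated and $M>0$. If $u\in\W$ is analytic on $H\cup\bigcup_j\Delta_j$, then there is $f\in\Dir$ with $f(z_j)=u(z_j)$ for all $j$ and $\|f\|_\Dir\le C(M,\eta)\|u\|_\W$. So the traces of $\Dir$ on $Z$ are exactly the traces of such functions $u$.
\end{cor}

\begin{proof}
If $b_\T=\infty$, take $f=u$. Otherwise take $f=u-v$, where $v$ is given by Proposition~\ref{P:Main} for $w=\dbar u$.
\end{proof}

\subsubsection{Carleson integrals.}
We next show that an analytic function which vanishes on $Z$ is small on the hull. As in \cite{Mal26}, put
\[
\Carl(f)=\int_\T\int_\T\frac{(|f(s)|^2-|f(t)|^2)(\log|f(s)|^2-\log|f(t)|^2)}{|s-t|^2}\,dm(s)\,dm(t).
\]
Let $\nu_z$ be harmonic measure at $z$. Carleson's formula (\cite{Car60}, \cite[Chapter 7]{EKMR14}) implies that every non-zero $f\in\Dir$ satisfies
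\begin{equation}\label{E:Carleson}
D(f)\ge\tfrac12\Carl(f)+\sum_{a\in\D:\,f(a)=0}\int_\T|f|^2\,d\nu_a .
\end{equation}
See \cite{BEK26} for a recent use of the formula in the study of zero sets. We also need two standard consequences of the M\"obius invariance of $D$:
\begin{equation}\label{E:Osc}
\int_\T|f-f(z)|^2\,d\nu_z\le D(f),\qquad|f(z)-f(w)|^2\le D(f)\log\frac1{1-\rho(z,w)^2}.
\end{equation}

\begin{prop}\label{P:Rigid}
There is a numerical constant $M_0$ with the following property. If $f\in\Dir$ vanishes at all points of $Z$, with at most one exception, then $|f(z)|^2\le D(f)$ whenever $h(z)>M_0$.
\end{prop}

\begin{proof}
Suppose that $|f(z)|=1$ and $D(f)<1$. We must bound $h(z)$ by a numerical constant.

Let $n'_Q$ and $b'_Q$ be formed from $Z$ without the exceptional point. Then $n$ and $n'$ differ on at most one arc $Q_0$, and we claim that $b_Q\le2b_Q'$. At a finite stage, $b_Q=b'_Q$ unless $Q\supseteq Q_0$, and $b_{Q_0}\le b'_{Q_0}+1$. The claim passes to the ancestors of $Q_0$ by \eqref{E:Rec}, since $\sqrt2X-1\le2(X-1)$ for $X\ge2$.

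Let $x_Q=\exp\big(|Q|^{-1}\int_Q\log|f|\,dm\big)$ and $y_Q=|Q|^{-1}\int_Q|f|^2\,dm$. Then $x_Q^2=x_{Q_+}x_{Q_-}$ and $2y_Q\ge x_{Q_+}^2+x_{Q_-}^2$. By Jensen's inequality,
\begin{align*}
(x_{Q_+}-x_{Q_-})^2&\le2(y_Q-x_Q^2)\le2y_Q\log\frac{y_Q}{x_Q^2}\\
&\le\frac1{|Q|^2}\int_Q\int_Q(|f(s)|^2-|f(t)|^2)(\log|f(s)|^2-\log|f(t)|^2)\,dm(s)\,dm(t).
\end{align*}
We have $\sum_{Q\ni s,t}|Q|^{-2}\lesssim|s-t|^{-2}$. Also $x_Q^2\le y_Q\lesssim\int|f|^2\,d\nu_a$ for $a\in T_Q$. So \eqref{E:Carleson} gives
\begin{equation}\label{E:Dyadic}
\sum_Q\big[(x_{Q_+}-x_{Q_-})^2+n_Q'x_Q^2\big]\lesssim D(f)<1 .
\end{equation}
The recursion \eqref{E:Rec} and the inequality of arithmetic and geometric means show that
\[
(b_Q'-1)x_Q^2\le(b'_{Q_+}-1)x_{Q_+}^2+(b'_{Q_-}-1)x_{Q_-}^2+(x_{Q_+}-x_{Q_-})^2+n'_Qx_Q^2 .
\]
We iterate this at a finite stage, use \eqref{E:Dyadic}, and pass to the limit. This yields $(b_P'-1)x_P^2\lesssim1$ for every $P$. Hence, by \eqref{E:Mass},
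\[
\sigma_P\le2\log(2b_P')\lesssim1+\frac1{|P|}\int_P\log^-|f|\,dm .
\]
Let $z\in T_R$. The function $\sum_{P\in\N(R)}|R||P|^{-2}1_P$ is at most a constant times the Poisson kernel at $z$. So \eqref{E:hBounds} gives $h(z)\lesssim1+\int\log^-|f|\,d\nu_z$. Finally, $\int\log|f|\,d\nu_z\ge\log|f(z)|=0$, and therefore
\[
\int\log^-|f|\,d\nu_z\le\int\log^+|f|\,d\nu_z\le\int|f-f(z)|\,d\nu_z\le1
\]
by \eqref{E:Osc}.
\end{proof}

\subsubsection{Proof of Theorem~\ref{T:Onto}}

Suppose that $Z$ is onto interpolating. Apply the open mapping theorem to the restriction map, with the graph norm on its domain. It gives $f_j\in\Dir$ with $f_j(z_k)=\delta_{jk}$ and $\|f_j\|_\Dir^2\lesssim1/d(z_j)$. By \eqref{E:Osc}, $Z$ is separated, and so $d(z_j)\to\infty$. For large $j$, the same estimate shows that $|f_j|\ge2/3$ on $\Delta_j$ and $|f_j|\le1/3$ on the other disks. Proposition~\ref{P:Rigid} shows that $|f_j|\le1/3$ on $H$. The test function $\min\big(1,(3|f_j|-1)_+\big)$ now proves \eqref{E:CapCond}.

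Conversely, suppose that $Z$ is separated and that \eqref{E:CapCond} holds. For all $j\ge j_0$ there is $u_j\in\W$ with $0\le u_j\le1$ and $\|u_j\|_\W^2\lesssim1/d(z_j)$, which equals $1$ on $\Delta_j$ and vanishes on $H$ and on the other disks. Let $(a_j)$ be a non-negative, finitely supported sequence which vanishes for $j<j_0$, and put $u=\max_{j\ge j_0}a_ju_j$. Then
\[
\|u\|_\W^2\le\sum_{j\ge j_0}a_j^2\|u_j\|_\W^2\lesssim\sum_j\frac{a_j^2}{d(z_j)} .
\]
The function $u$ equals $a_j$ on each $\Delta_j$ and vanishes on $H$. Corollary~\ref{C:Trace} gives $f\in\Dir$ with $f(z_j)=a_j$ and $\|f\|^2_\Dir\lesssim\sum_ja_j^2/d(z_j)$. By linearity and weak compactness, we can interpolate all square-summable data which vanish for $j<j_0$.

In particular, some $f\in\Dir$ equals $1$ at $z_{j_0}$ and vanishes on the rest of $Z$. Then $(z-z_{j_0})f$ is a non-zero function in $\Dir$ which vanishes on $Z$. Dividing it by a suitable power of $z-z_j$, we get a function in $\Dir$ which vanishes at every point of $Z$ except $z_j$. This takes care of the finitely many remaining indices. \qed

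\subsection{Porosity in capacity}

\subsubsection{The weight of a porous set.}
We always have $r_Q\le1/2$, with equality on marked arcs. If $Q$ is unmarked, then $X_Q=X_{Q_+}\cup X_{Q_-}$. Optimizing the division of mass between the halves gives
\begin{equation}\label{E:Series}
r_{Q_+}+r_{Q_-}=\frac{r_Q}{1-r_Q}.
\end{equation}

\begin{lem}\label{L:Porous}
If $(Z,E)$ is porous in capacity, then the weight $t=r$ is admissible and $h$ is bounded.
\end{lem}

\begin{proof}
Condition (W1) follows from \eqref{E:Series}, and is trivial on marked arcs.

For (W2), let $\sigma_Q^n$ be the part of the sum $\sigma_Q$ which comes from arcs longer than $2^{-n}$, and let $L=\sup_Q\sigma^n_Q<\infty$. We claim that
\begin{equation}\label{E:Packing}
\sigma^n_Q\le C_Lr_Q,\qquad C_L=\max(3,4L).
\end{equation}
This is clear if $r_Q\ge1/4$ or $|Q|\le2^{-n}$. Otherwise, upward induction and \eqref{E:Series} give
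\[
\sigma_Q^n=r_Q+\tfrac12(\sigma^n_{Q_+}+\sigma^n_{Q_-})\le r_Q+\tfrac23C_Lr_Q\le C_Lr_Q .
\]
Suppose that $L\ge1$. Each $Q$ contains an arc $P$ with $|P|=2^{-i}|Q|$, $i\le k$, and $r_P\le1/8$. By \eqref{E:Packing}, $\sigma_P^n\le L/2$. Hence
\[
\sigma^n_Q\le i/2+(1-2^{-i})L+2^{-i}L/2\le k/2+L-2^{-k-1}L ,
\]
and so $L\le k2^k$. Letting $n\to\infty$ in \eqref{E:Packing}, we get $\sigma_Q\lesssim r_Q$ for all $Q$. This gives (W2) and $\sigma_\T<\infty$, and $h$ is bounded by \eqref{E:hBounds}.

The second half of (W3) is a dyadic form of Kellogg's theorem. If it fails, then for some $\ell$ the set $\{\zeta\in E:\sum_{Q\ni\zeta}r_Q\le\ell\}$ carries a probability measure $\mu$ of finite energy. Put $e_Q=\sum_{P\subseteq Q}\mu(P)^2<\infty$. Since $\mu(Q)^2\le r_Qe_Q$, we have $e_{Q_+}+e_{Q_-}\ge(1-r_Q)e_Q$. By iteration,
\[
e_\T\le\sum_{|Q|=2^{-n}}e_Q\prod_{P\supsetneq Q}(1-r_P)^{-1}\le e^{2\ell}\sum_{|Q|=2^{-n}}e_Q .
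\]
The last sum is a tail of the convergent series $e_\T$, so it tends to $0$. This is a contradiction.
\end{proof}

\subsubsection{Proof of Theorem~\ref{T:Free}}

Suppose that $(Z,E)$ is porous in capacity, and let $u\in\W$ have mean $a_j$ over $\Delta_j$. Take standard cut-off functions $\chi_j$, equal to $1$ on $\Delta_j$ and supported in the doubled disks. By the Poincar\'e inequality, $\sum_j\chi_j(a_j-u)$ converges in $W_0^{1,2}(\D)$. Adding this sum to $u$ does not change the trace, so we may assume that $u=a_j$ on $\Delta_j$. By Lemma~\ref{L:Porous}, we can apply Proposition~\ref{P:Main} with $M>\sup h$ and $w=\dbar u$. Then $f=u-v$ is the required function.

Conversely, suppose that $(Z,E)$ is free. By the open mapping theorem, $f$ can always be chosen with $\|f\|_\Dir\lesssim\|u\|_\W$. If porosity fails, then for every large $k$ there is $Q$ such that $r_P>1/8$ for all $P\subseteq Q$ with $|P|\ge2^{-k}|Q|$. Passing to a subarc, we may assume that $|Q|\le1/4$. Let $Q'$ and $Q''$ be the dyadic subarcs of length $2^{-6}|Q|$ at the two ends of $Q$. Choose $u$ with $\|u\|_\W\lesssim1$ which equals $1$ within distance $|Q|$ of $Q'$ and vanishes within distance $|Q|$ of $Q''$. Let $f$ interpolate $u$, with $D(f)\lesssim1$.

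Let $o_P$ be the oscillation of $f$ on the union of $T_P$ and its parent box. By the mean value property for $f'$, we have $\sum_Po_P^2\lesssim D(f)$. Fix a dyadic arc $J\subseteq Q''$ of length $2^{-k}|Q|$, and a probability measure $\mu$ on $X_J$ with $\sum_{P\subseteq J}\mu(P)^2\le8$. This measure does not charge polar sets. So for $\mu$-a.e. $\zeta$, either $f$ has a zero in a box $T_P$ with $\zeta\in P\subseteq J$, or $f$ has radial limit $0$ at $\zeta$. In both cases $\sup_{T_J}|f|\le\sum_{\zeta\in P\subseteq J}o_P$. Integration against $\mu$ gives
\[
\sup_{T_J}|f|^2\le\Big(\sum_{P\subseteq J}o_P\,\mu(P)\Big)^2\le8\sum_{P\subseteq J}o_P^2 .
\]
Put $g(z)=f\big((1-2^{-k}|Q|)z\big)$ and $\nu=\nu_{z_Q}$. On $Q$, the measure $\nu$ is comparable to $m/|Q|$. Summing over $J$, we obtain $\int_{Q''}|g|^2\,d\nu\lesssim2^{-k}$. Since $\nu(Q'')\gtrsim1$ and $D(g)\le D(f)$, the first estimate in \eqref{E:Osc} gives $|g(z_Q)|\lesssim1$, and then $\int_\T|g|^2\,d\nu\lesssim1$. By Jensen's inequality,
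\[
\log|g(z_Q)|^2\le\nu(Q'')\log(C2^{-k})+C ,
\]
so $g(z_Q)\to0$ as $k\to\infty$. The same argument for $1-f$ and $Q'$ shows that $g(z_Q)\to1$. This contradiction proves the theorem. \qed

\subsection{The construction of a sequence caught in its own hull}

The following example uses the subdivision from \cite{Mal26}, applied once on each of infinitely many arcs.

\begin{prop}\label{P:Example}
There is a separated sequence $Z$ which satisfies \eqref{E:CapCond} with $H$ deleted and is the zero set in $\D$ of an analytic function smooth up to $\T$, but which is not onto interpolating.
\end{prop}

\begin{proof}
For $k\ge1$, put $q=4k+10$ and $n=q2^q$. Let $I_k$ be the dyadic arc of length $2^{-q}$ which contains $p_k=e^{i2^{-k}}$, and let $U_k\subset I_k$ be the dyadic arc of length $4^{-q}$ which contains $p_k$. Divide $U_k$ into $2^n$ equal arcs $J$. In each $J$, take a dyadic arc $J'$ of length $2^{-n}|J|$ with an endpoint at $\zeta_J$. Let $Z$ consist of all the points $z_{I_k}$ and $z_{J'}$. This is a separated Blaschke sequence, and $d(z_{I_k})\asymp q$, $d(z_{J'})\asymp n$.

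For $0<2a<a'<1$, there is a logarithmic cut-off which equals $1$ within distance $a$ of a given point, vanishes beyond distance $a'$, and has squared $\W$-norm $\lesssim1/\log(a'/a)$. For $z_{J'}$, use the cut-off at $\zeta_J$ with radii $20|J'|$ and $|J|$. For $z_{I_k}$, use $\varphi_1(1-\varphi_2)$, where $\varphi_1$ and $\varphi_2$ are the cut-offs at $p_k$ with radii $20|I_k|,|I_k|^{1/2}$ and $20|U_k|,|I_k|/4$. These test functions prove \eqref{E:CapCond} with $H$ deleted.

Outside the arcs $\{|\zeta-p_k|\le20|U_k|\}$, we have $\dist(\zeta,Z)\gtrsim\inf_k|\zeta-p_k|$. On the $k$-th of these arcs, $\log(1/\dist(\zeta,Z))\lesssim n$. Since $\sum_kn|U_k|=\sum_kq2^{-q}<\infty$, the function $\log\dist(\zeta,Z)$ is integrable on $\T$. By \cite{TW71}, a Blaschke sequence with this property is the zero set in $\D$ of an analytic function smooth up to $\T$.

Finally, put $c_Q=b_Q-1$, so that $c_{J'}\ge1$. By \eqref{E:Rec}, either half $P$ of $Q$ satisfies $c_P\le c_Q+c_Q^2/4$, whence $1/c_Q\le1/c_P+1/4$. So $c_J\ge(1+n/4)^{-1}$. Also $c_Q\ge2\min(c_{Q_+},c_{Q_-})$, and so
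\[
c_{U_k}\ge\frac{2^n}{1+n/4}\ge e^{n/2}.
\]
Since $b_Q\ge\sqrt{b_{Q_\pm}}$, it follows that $\log b_{I_k}\ge2^{-q}n/2=q/2$. By \eqref{E:Mass}, $h(z_{I_k})\gtrsim\sigma_{I_k}\ge q/4$. Thus $z_{I_k}\in H$ for all large $k$, and the corresponding capacities in \eqref{E:CapCond} are infinite. By Theorem~\ref{T:Onto}, $Z$ is not onto interpolating.
\end{proof}

\end{document}
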